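\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\exend}{\hfill$\Diamond$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
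\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On integrality in crystalline measures and $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fourier quasicrystals with positive integer masses are rigid. Euler products with
integer coefficients and a functional equation are expected to be rigid as well: they
should come from arithmetic and satisfy the Riemann hypothesis. We show that this
expectation fails in large degree. Let $G$ be an alternating group on more than $1000$
letters, or the Monster. We attach a Frobenius element of $G$ to each prime, in a
continuum of ways, such that Chebotarev's law holds and the $L$-functions of \emph{all}
representations of $G$ have exactly the poles and functional equations predicted for a
Galois extension of $\QQ$. Yet those of all non-trivial representations vanish at
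$s=2/3$. In particular, a zeta function can have the Euler factors, the pole and the
functional equation of a Dedekind zeta function and still violate the Riemann
hypothesis. The same construction yields a crystalline Fourier eigenmeasure whose masses
are $\pm1$ and form a completely multiplicative sequence. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Summation formulae of Poisson type and functional equations of Riemann type are two
forms of the same identity \cite{KM58}. In 2009, Dyson suggested that a classification
of summation formulae might shed light on the Riemann hypothesis \cite{Dy09}. In both
subjects, integrality is the assumption from which one expects a classification to
follow. We recall the evidence for this, first for measures and then for Dirichlet
series. Our results, which limit this principle, are described in
Section~\ref{sec:results}.

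\subsection{Crystalline measures with integer masses}

Following Meyer \cite{Mey16}, a tempered distribution $\mu$ is a \emph{crystalline
measure} if $\mu$ and $\widehat\mu$ are measures with locally finite support. It is a
\emph{Fourier quasicrystal} if $|\mu|$ and $|\widehat\mu|$ are tempered, too. C\'ordoba
showed that uniformly discrete supports with unit masses on both sides only occur for
lattices \cite{Co89}. In 2020, Kurasov and Sarnak found aperiodic Fourier quasicrystals
with unit masses on one side \cite{KS20}. Olevskii and Ulanovskii then proved that all
such measures on the line count the zeros of exponential polynomials \cite{OU20}. The
classification has recently been carried to higher dimensions by Wei \cite{Wei26} and by
Alon and Kummer \cite{AK26}.

\subsection{Exotic crystalline measures}

With arbitrary masses, there is much more freedom. An early example is Guinand's odd
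Fourier eigenmeasure, which is supported in the set of points $\pm\sqrt n/2$
\cite{Gu59,Mey16}. Kolountzakis obtained further examples by adding up periodic measures
with growing gaps around the origin \cite{Ko16}. Building on work of Favorov,
Maz\'a\v{c}, Richard and Strungaru used such sums to show that a crystalline
eigenmeasure need not be almost periodic, even as a distribution \cite{MRS26}. A
different source of examples is Fourier interpolation \cite{RV19}. Kulikov, Nazarov and
Sodin proved that any two sufficiently dense sets, such as $\{\pm n^{1/d}\}$ with $d>2$,
carry a crystalline measure and its transform \cite{KNS}. Here, the masses arise by
duality from a uniqueness theorem, which gives no control over their arithmetic nature.

\subsection{The Selberg class}

Under the Mellin transform, an eigenmeasure on $\{\pm cn^{1/d}\}$ becomes an ordinary
Dirichlet series with a functional equation of degree $d$. Selberg \cite{Se92}
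considered the class of Dirichlet series that have an analytic continuation, a
functional equation, an Euler product, and coefficients of size $O(n^\eps)$. He
conjectured that the Riemann hypothesis holds throughout this class. The degree is
conjectured to be an integer, which is known for degrees below $2$ by work of Conrey and
Ghosh \cite{CG93} and of Kaczorowski and Perelli \cite{KP11}.

\smallskip

The classical counterexamples to the Riemann hypothesis all omit one of the axioms. The
function of Davenport and Heilbronn has no Euler product \cite{DH36}; see Furmaniak's
thesis \cite{Fu15} for a study of general Dirichlet series with given growth or
functional equation. Euler products with prescribed zeros were constructed over Beurling
primes by Diamond, Montgomery and Vorhauer \cite{DMV06}, over the ordinary primes by
Seip \cite{Se20}, and with coefficients $\pm1$ by Bochkov \cite{Bo23}. These
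constructions do not provide a functional equation.

\subsection{Integrality and Artin $L$-functions}

The $L$-functions of arithmetic have more structure than Selberg required. Farmer,
Pitale, Ryan and Schmidt \cite{FPRS19} gave precise axioms for their gamma factors,
conductors and Euler factors. Conjecturally, a primitive function that satisfies these
axioms and has algebraic integer coefficients in a fixed number field comes from a
motive.

\smallskip

The most rigid example is the system of Artin $L$-functions of a Galois extension of
$\QQ$ with group $G$. At each unramified prime, only finitely many Euler factors are
possible, and a single conjugacy class of $G$ determines them for all representations at
once. The system is closed under tensor products and under symmetric and exterior
powers. It satisfies Chebotarev's law, and it contains Dedekind zeta functions, whose
coefficients are non-negative integers. Do these properties, together with the
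functional equations and Artin's holomorphy conjecture, characterise Galois extensions?
Do they imply the Riemann hypothesis?

\subsection{Overview of the article}\label{sec:results}

We answer both questions in the negative. Our general result is
Theorem~\ref{thm:main}. Take any finite group $G$, and prescribe for each non-trivial
irreducible character a functional equation of degree at least $1000$ and sufficiently
large conductor. Then one can attach elements of $G$ to the primes, in an
equidistributed way, such that all resulting $L$-functions are entire and satisfy the
prescribed equations. One can also prescribe finitely many zeros off the critical line,
and there is a continuum of solutions.

\smallskip

If $G$ is simple and has no small representations, the prescribed equations may be taken
to be Artin's. We obtain systems of local Galois representations that have all the
properties listed above but violate the Riemann and the Lindel\"of hypothesis
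(Theorem~\ref{thm:artin}). They include zeta functions of Dedekind type with a zero at
$s=2/3$ (Corollary~\ref{cor:dedekind}). For the group of order two, we obtain a
crystalline measure
\[
\mu\,=\,\sum_{n=1}^\infty a(n)\bigl(\delta_{cn^{1/d}}-\delta_{-cn^{1/d}}\bigr)
\qquad\text{with}\qquad \widehat\mu\,=\,-\ii\mu\,,
\]
where $a\colon\NN\to\{\pm1\}$ is completely multiplicative (Theorem~\ref{thm:cryst}).

\smallskip

As the unknowns range over a finite set, they cannot be adjusted continuously. We
instead choose them in dyadic blocks, and we keep the functional equation exactly true
at each stage by means of a small density beyond the current block. This needs three
tools. The first moves an error with many vanishing moments far to the right. It rests
on an uncertainty inequality in the spirit of Nazarov \cite{Na94} and on duality, as in
\cite{KNS}; adding solutions with growing gaps follows \cite{Ko16,MRS26}. The second
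tool produces the vanishing moments by discrete choices. It combines the rounding
argument of Beck and Fiala \cite{BF81} with the idea, taken from exponentially accurate
one-bit quantisation \cite{Gu03}, of passing errors on to later variables. The third
tool keeps the contribution of the composite numbers, which is dictated by earlier
choices, small enough for the primes to compensate it.

\smallskip

Our results say nothing about the Riemann hypothesis for actual number fields, and we do
not control twists by Dirichlet characters. The bound $1000$ has not been optimised.
Heuristically, the coefficients up to $X$ have to meet $X^{2/d}$ conditions to
$X^{2/d}$ digits each, which suggests a change of behaviour at $d=4$. Does integrality
enforce rigidity below that degree?

\medskip

Section~\ref{sec:prelim} fixes the setting. The first tool is developed in
Section~\ref{sec:sweep}, and the other two in Section~\ref{sec:tools}.
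Section~\ref{sec:main} contains the construction and its consequences for
$L$-functions. We return to crystalline measures in Section~\ref{sec:cryst}.

\section{Preliminaries}\label{sec:prelim}

We identify a locally integrable function with the measure that has it as its density.
We write $|I|$ for the length of an interval, $\|\nu\|$ for the total variation of a
measure, $d_r$ for the $r$-fold divisor function, and $\lg$ for the logarithm to base
$2$. Constants $C,c>0$ and implied constants may depend on the group, the background
sequence, the gamma factors and the data $\kappa,\eta,Z$ introduced below. They never
depend on $Q$, $q$, $X$, $k$, $k_0$ or on a test function.

\smallskip

We use two results from number theory. By Ingham's theorem \cite{In37}, we have
\begin{equation}\label{eq:ingham}
\pi(x+y)-\pi(x)\,\sim\, y/\log x \qquad (x\to\infty,\ x^{0.63}\leq y\leq x)\,.
\end{equation}
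By Shiu's theorem \cite{Sh80}, we have for fixed $r$
\begin{equation}\label{eq:shiu}
\sum_{x\leq n\leq x+y}d_r(n)\,\ll\, y\,(\log x)^{r-1}
\qquad (x\geq2,\ x^{1/2}\leq y\leq 3x)\,.
\end{equation}

\subsection{Frobenius sequences}

Fix a non-trivial finite group $G$. Let $\cX$ be the set of its non-trivial irreducible
characters, and put $m=\max_{\chi\in\cX}\chi(1)$.

\begin{definition}[Frobenius sequence]\label{def:frob}
A \emph{Frobenius sequence} is a family $\sigma=(\sigma_p)$ of elements of $G$, indexed
by the primes. If $\chi\in\cX$ is the character of the representation $\rho$, we set
\[
L_p(s,\chi)=\det\bigl(1-p^{-s}\rho(\sigma_p)\bigr)^{-1}
=\exp\sum_{i\geq1}\frac{\chi(\sigma_p^i)}{i\,p^{is}}\,,
\qquad
L(s,\chi)=\prod_pL_p(s,\chi)=\sum_{n\geq1}\frac{a_\chi(n)}{n^s}\,.
\]
We also allow for one \emph{exceptional prime} $q$. Its Euler factors are fixed in
advance to be $L_q(s,\chi)=(1-q^{-s})^{-e_\chi}$, with integers
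$0\leq e_\chi=e_{\overline\chi}\leq\chi(1)$.
\end{definition}

The coefficients of $L(s,\chi)^{\pm1}$ are bounded in modulus by $d_m(n)$. The vectors
$a(n)=(a_\chi(n))_{\chi\in\cX}$ and $v(g)=(\chi(g))_{\chi\in\cX}$ lie in the real vector
space
\[
\cV\,=\,\bigl\{z\in\CC^{\cX}\,:\,z_{\overline\chi}=\overline{z_\chi}\,\bigr\}\,,
\]
and $a(p)=v(\sigma_p)$ for $p\neq q$. As orthonormal coordinates on $\cV$, we use
$z_\chi$ for each real character, and $\Re z_\chi$ and $\Im z_\chi$ for one character
from each non-real conjugate pair.

\begin{lemma}[moves]\label{lem:moves}
Let $\cW=\{v(g')-v(g):g,g'\in G\}$. Every $z\in\cV$ is a linear combination of the
elements of $\cW$ with non-negative coefficients of size $O(|z|)$. Moreover,
$\max_{w\in\cW}\langle z,w\rangle\gg|z|$.
\end{lemma}

\begin{proof}
Since $\cW=-\cW$, it suffices to show that $\cW$ spans $\cV$. The numbers
$c_g=|G|^{-1}\sum_\chi z_\chi\overline{\chi(g)}$ are real. By the orthogonality
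relations, $\sum_gc_g=0$ and $\sum_gc_gv(g)=z$. Hence $z=\sum_gc_g(v(g)-v(1))$.
\end{proof}

Our construction modifies a random sequence on a sparse set of primes. The cancellation
that we need is of a kind that goes back to Wintner \cite{Wi44}.

\begin{lemma}[background sequence]\label{lem:background}
There is a Frobenius sequence $\sigma^0$, with $L$-functions $L^0(s,\chi)$, that has the
following properties.
\begin{itemize}
\item[(i)] For each $g\in G$, we have
$\#\{p\leq x:\sigma^0_p=g\}=\pi(x)/|G|+O(x^{3/5})$.
\item[(ii)] For each $\chi\in\cX$, the sum of the coefficients of $L^0(s,\chi)^{\pm1}$
up to $x$ is $O(x^{2/3})$. This holds uniformly in the choice of an exceptional prime.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the $\sigma^0_p$ independently and uniformly in $G$. Then (i) holds almost
surely, by Hoeffding's inequality and the Borel--Cantelli lemma.

Suppose first that there is no exceptional prime, and let $b(n)$ be the coefficients of
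$L^0(s,\chi)^{\pm1}$. As $b(p)=\pm\chi(\sigma^0_p)$ has mean zero, the expectation of
$b(n_1)\cdots b(n_4)\overline{b(n_5)\cdots b(n_8)}$ vanishes if some prime divides
$n_1\cdots n_8$ exactly once. There are $O(x^4)$ squarefull numbers up to $x^8$. Hence
the eighth moment of $|\sum_{n\leq x}b(n)|$ is $O_\eps(x^{4+\eps})$, and this quantity
exceeds $x^{2/3}$ with probability $O_\eps(x^{-4/3+\eps})$. This is summable over
$x\in\NN$, so (ii) holds almost surely.

An exceptional prime multiplies $L^0(s,\chi)^{\pm1}$ by a series $\sum_ic_iq^{-is}$ with
$|c_i|\leq d_{2m}(q^i)$. This increases the implied constant at most by the factor
$\sum_i|c_i|q^{-2i/3}\leq(1-2^{-2/3})^{-2m}$.
\end{proof}

We fix $\sigma^0$ from now on.

\subsection{Functional equations and self-dual measures}

Fix numbers $0<\kappa\leq1$ and $0<\eta\leq\frac14$. Our functional equations relate $s$
to $\kappa-s$. The case of $L$-functions is $\kappa=1$, whereas small $\kappa$ is needed
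for crystalline measures. Also fix a finite, possibly empty, set
\[
Z\,\subset\,\{s\in\CC\,:\,|\Re s-\kappa/2|<\eta\}\setminus\{\kappa/2\}
\]
that is invariant under $s\mapsto\overline s$ and $s\mapsto\kappa-s$. Choose
$0\leq\eta_0<\eta$ with $|\Re s-\kappa/2|\leq\eta_0$ on $Z$. The polynomial
$\varPi(s)=\prod_{s'\in Z}(s-s')$ is real and satisfies $\varPi(\kappa-s)=\varPi(s)$.

\begin{definition}[admissible gamma factor]
A finite product $\gamma(s)=\prod_j\Gamma(\lambda_js+\mu_j)$ with $\lambda_j>0$ and
$\mu_j\in\RR$ has \emph{degree} $d=2\sum_j\lambda_j$. It is \emph{admissible} if
\[
d\geq1000\,,\qquad d\eta>1\,,\qquad\text{and}\qquad
\lambda_j(\kappa/2-\eta)+\mu_j>0\quad\text{for all }j\,.
\]
\end{definition}

For $\kappa=1$ and $\eta=\frac14$, every gamma factor with $d\geq1000$ and $\mu_j\geq0$
is admissible. Fix an admissible $\gamma$, a sign $\omega=\pm1$ and a number $Q\geq1$.
The function $\gamma$ is holomorphic for $\Re s\geq\kappa/2-\eta$ and decays
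exponentially in vertical strips. Thus
\[
\varphi(u)\,=\,\frac1{2\pi\ii}\int_{\Re z=\eta}
\frac{\gamma(\kappa/2+z)}{\varPi(\kappa/2+z)}\,\ee^{-zu}\dd z
\]
is a real function on $\RR$, which is $O_\alpha(\ee^{-\alpha u})$ for every
$\alpha>\eta_0$. Let $\cH$ be the real span of the functions
$u\mapsto\varphi(u-t)-\omega\varphi(u+t)$ with $t\in\RR$. This space does not depend on
$Q$. Our test functions form the space
\[
\cF\,=\,\bigl\{x\mapsto x^{-\kappa/2}h\bigl(\log(x/Q)\bigr)\,:\,h\in\cH\bigr\}\,.
\]
They decay at infinity faster than any power.

\begin{definition}[self-dual measure]
A real measure $\nu$ on $[1,\infty)$ whose variation grows at most polynomially is
\emph{self-dual} for $(\gamma,Q,\omega)$ if $\int f\dd\nu=0$ for all $f\in\cF$.
\end{definition}

The link to functional equations is Riemann's classical argument.

\begin{lemma}[functional equation]\label{lem:hecke}
Let $\sum_na_n\delta_n$ be self-dual. Then $\varLambda(s)=Q^s\gamma(s)\sum_na_nn^{-s}$
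extends to an entire function of finite order that is bounded in vertical strips,
vanishes on $Z$, and satisfies $\varLambda(s)=\omega\varLambda(\kappa-s)$.
\end{lemma}

\begin{proof}
Self-duality means that
\begin{equation}\label{eq:theta}
\vartheta(-t)=\omega\,\vartheta(t)\,,\qquad\text{where}\quad
\vartheta(t)=\sum_na_nn^{-\kappa/2}\varphi\bigl(t+\log(n/Q)\bigr)\,.
\end{equation}
For all large $\alpha$, we have $\vartheta(t)=O(\ee^{-\alpha t})$, and hence
$\vartheta(t)=O(\ee^{-\alpha|t|})$, with constants that may depend on all data. Thus
$\int\vartheta(t)\ee^{zt}\dd t$ is entire and bounded in vertical strips, and it is
multiplied by $\omega$ under $z\mapsto-z$. For large $\Re z$, it equals
$Q^{-\kappa/2}(\varLambda/\varPi)(\kappa/2+z)$. This gives the continuation, the zeros
and the functional equation. The growth properties follow from Stirling's formula in a
right half-plane, the functional equation and the Phragm\'en--Lindel\"of principle.
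\end{proof}

\subsection{Extrapolation}

We will need two elementary estimates.

\begin{lemma}[polynomials]\label{lem:legendre}
Let $I$ be an interval, let $x\in\RR$ have distance at most $t|I|$ from $I$, and let
$K\geq0$ be an integer. There is a function $r$ on $I$ with
$|r|\leq(K+1)^2\ee^{2K\sqrt t}/|I|$ such that $\int_IrP=P(x)$ for all polynomials $P$ of
degree at most $K$.
\end{lemma}

\begin{proof}
We may assume $I=[-1,1]$. Take $r(y)=\sum_{j\leq K}(j+\frac12)P_j(x)P_j(y)$, where the
$P_j$ are the Legendre polynomials. We have $|P_j|\leq1$ on $I$. As
$|x|\leq1+2t\leq\cosh(2\sqrt t)$, Laplace's integral for $P_j$ gives
$|P_j(x)|\leq\ee^{2j\sqrt t}$.
\end{proof}

\begin{lemma}[propagation of smallness]\label{lem:prop}
Let $a\in\RR$ and $\ell>0$. Let $F$ be holomorphic with $|F|\leq1$ on the disc
$|u-a|\leq900\ell$. If the mean of $|F|$ over $[a,a+\ell]$ is at most $\eps$, then
$|F|\leq2\sqrt\eps$ on $[a-\ell,a]$.
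\end{lemma}

\begin{proof}
We may assume $0<\eps\leq1$. Choose $K\geq0$ with $30^K\leq\eps^{-1/2}<30^{K+1}$. On
$[a-\ell,a+\ell]$, the Taylor polynomial of degree $K$ at $a$ differs from $F$ by at
most $\eps'=900^{-K}/899$. Apply Lemma~\ref{lem:legendre} to it with $t=1$, and note
that $(K+1)^2\ee^{2K}\leq30^K$. On $[a-\ell,a]$, we get
$|F|\leq30^K(\eps+\eps')+\eps'\leq2\sqrt\eps$.
\end{proof}

\section{Completing a measure to a self-dual one}\label{sec:sweep}

In this section, $\gamma$ and $\omega$ are fixed. For $h\in\cH$ and $V\in\RR$, we write
\[
\|h\|_\eta=\int_\RR|h(u)|\,\ee^{\eta u}\dd u\qquad\text{and}\qquad
T_h(V)=\int_V^\infty|h(u)|\,\ee^{\eta u}\dd u\,.
\]

\subsection{An uncertainty inequality}

The functions in $\cH$ behave like Fourier eigenfunctions. In particular, each of them
is analytic up to an error that is controlled by its own tail.

\begin{lemma}[decomposition of test functions]\label{lem:decomp}
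Let $h\in\cH$, and put $B=4500\,d$.
\begin{itemize}
\item[(a)] For $u\leq0$, we have $|h(u)|\ll\ee^{-\eta_0u}\|h\|_\eta$. There is a
constant $u_0>0$, independent of $h$, such that $\|h\|_\eta\leq2T_h(-u_0)$.
\item[(b)] For every $V\geq0$, we can write $h=h_1+h_2$ with $h_1$ entire and
\begin{align*}
|h_1(u)|&\ll\ee^{\eta|\Re u|}\exp\bigl(C\ee^{(\Re u+V)/d}\bigr)\|h\|_\eta
&&(|\Im u|\leq B)\,,\\
|h_2(u)|&\ll\ee^{\eta u}\,T_h(V) &&(u\in\RR)\,.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Put $\xi(z)=\gamma(\kappa/2-z)/\gamma(\kappa/2+z)$. Its poles are real and larger than
$\eta$. Consider the two sectors $\frac\pi4\leq|\arg(z-\eta)|\leq\frac\pi2$. For large
$z=x+\ii y$ in these sectors, $\lambda>0$ and $a\in\RR$, Stirling's formula gives
\[
\log\Bigl|\frac{\Gamma(a-\lambda z)}{\Gamma(a+\lambda z)}\Bigr|
=-2\lambda x\log|\lambda z|+2\lambda x-\lambda|y|\bigl(\pi-2|\arg z|\bigr)+O(1)\,.
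\]
As $|\arg z|\leq\pi/2$, we obtain $|\xi(z)|\ll(C/|z|)^{d\Re z}$ throughout the sectors.
Since $d\eta>1$, the integral
\[
\varPsi(u)\,=\,\frac1{2\pi\ii}\int_{\Re z=\eta}\xi(z)\,\ee^{zu}\dd z
\]
converges absolutely, and $|\varPsi(u)|\ll\ee^{\eta u}$ on $\RR$. For the same reason,
the contour may be turned to the rays $\arg(z-\eta)=\pm\pi/4$. This shows that $\varPsi$
is entire. On the rays, $|\Im z|\leq\Re z$. For $|\Im u|\leq B$ and
$Y=C\ee^{\Re u/d}$, we therefore get
\begin{equation}\label{eq:Psi}
|\varPsi(u)|\ll\int_\eta^\infty\Bigl(\frac Yx\Bigr)^{dx}\dd x
\ll Y^{d\eta}\int_0^\infty\Bigl(\frac Yx\Bigr)^{dx}\dd x
\ll\ee^{\eta\Re u}\exp\bigl(C\ee^{\Re u/d}\bigr)\,,
\end{equation}
where the last step uses $(Y/x)^x\leq2^{-x}\ee^{Y}$.

For $\Re z>\eta_0$, the transform $\widetilde h(z)=\int h(u)\ee^{zu}\dd u$ is the
product of $(\gamma/\varPi)(\kappa/2+z)$ and a linear combination of functions
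$\ee^{tz}-\omega\ee^{-tz}$. Hence it is meromorphic and satisfies
$\widetilde h(-z)=-\omega\,\xi(z)\widetilde h(z)$. In $\Re z\geq-\eta$, it has at most
simple poles, at the points $z_j$ of $Z-\kappa/2$. We move the line of integration in
the inversion formula from $\Re z=\eta$ to $\Re z=-\eta$, substitute $-z$ for $z$, and
apply Fubini's theorem. This yields
\begin{equation}\label{eq:repro}
h(u)\,=\,\sum_jc_j\ee^{-z_ju}-\omega\int_\RR\varPsi(u+v)h(v)\dd v
\end{equation}
with certain $c_j\in\CC$. The integral is $O(\ee^{\eta u}\|h\|_\eta)$. So the sum in
\eqref{eq:repro} has norm $O(\|h\|_\eta)$ in $L^1[0,1]$. As the finitely many
exponentials are linearly independent, we conclude that $c_j=O(\|h\|_\eta)$.

\noindent\textbf{Ad (a):} The first claim now follows from \eqref{eq:repro}. It implies
$\|h\|_\eta-T_h(-u_0)\ll\ee^{-(\eta-\eta_0)u_0}\|h\|_\eta$, which gives the second claim
for large $u_0$.

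\noindent\textbf{Ad (b):} Let $h_2$ be the contribution of $v>V$ to \eqref{eq:repro},
and let $h_1$ be the rest. Use the bound on the real line for $h_2$, and \eqref{eq:Psi}
for $h_1$.
\end{proof}

\begin{proposition}[uncertainty inequality]\label{prop:unc}
For all $h\in\cH$ and $V\geq0$, we have
\[
\|h\|_\eta\,\leq\,\exp\bigl(C\ee^{11V/(5d)}\bigr)\,T_h(V)\,.
\]
\end{proposition}

\begin{proof}
Assume $\|h\|_\eta=1$, and put $T=T_h(V)\leq1$ and $\ell=5d$, so that $B=900\ell$. Write
$h=h_1+h_2$ as above. Let $S=\exp(C_1\ee^{2V/d})$ with a large constant $C_1$. Then
$|h_1|\leq S$ at all points within distance $B$ of $[-u_0,V]$. As $h_1=h-h_2$, the mean
of $|h_1|$ over $[V,V+\ell]$ is $O(\ee^{\eta V}T)$, and thus at most $ST$.

We apply Lemma~\ref{lem:prop} to $h_1/S$ at the points $a=V,V-\ell,V-2\ell,\ldots$. For
$1\leq j\leq j_0=\lceil(V+u_0)/\ell\rceil$, induction gives $|h_1|\leq4S\,T^{2^{-j}}$ on
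$[V-j\ell,V-(j-1)\ell]$. With $\alpha=2^{-j_0}\gg\ee^{-V/(5d)}$, we obtain
\[
\tfrac12\,\leq\,T_h(-u_0)\,\leq\,T+\int_{-u_0}^V\bigl(|h_1|+|h_2|\bigr)\ee^{\eta u}\dd u
\,\leq\,S^2\,T^\alpha\,,
\]
provided that $C_1$ is large enough. Hence $T\geq(2S^2)^{-1/\alpha}$, which is the
claim.
\end{proof}

\subsection{Self-dual measures with a prescribed initial part}

By duality, these estimates produce self-dual measures. The constants below are uniform
in $Q$.

\begin{proposition}[completion]\label{prop:sweep}
There are constants $c_0\in(0,1)$ and $X_0$ such that the following hold.
\begin{itemize}
\item[(a)] Let $1\leq x\leq c_0Q$. There is a function $\psi$ on $[c_0Q,\infty)$ such
that $\delta_x+\psi$ is self-dual and $|\psi(y)|\ll Q^{\eta_0-\eta}y^{-1/4}$.
\item[(b)] Let $X\geq X_0$ and $K=\lceil X^{1/100}\rceil$. Let $\nu$ be a finite real
measure on $[X,3X]$ that annihilates all polynomials of degree at most $K$. There is a
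function $\psi$ on $[X^{9/2},\infty)$ such that $\nu+\psi$ is self-dual and
$|\psi(y)|\ll\|\nu\|(Xy)^{-1/4}$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that a measure $\nu$ satisfies
$|\int f\dd\nu|\leq b\int_Y^\infty|f(y)|y^{-1/4}\dd y$ for all $f\in\cF$. By the
Hahn--Banach theorem and the duality of $L^1$ and $L^\infty$, there is then a function
$\psi$ on $[Y,\infty)$ with $|\psi(y)|\leq by^{-1/4}$ such that $\nu+\psi$ annihilates
$\cF$. So it suffices to prove inequalities of this form. Let
$f(x)=x^{-\kappa/2}h(\log(x/Q))$ with $h\in\cH$, and note that
\[
T_h(V)\,=\,Q^{-\eta}\int_{Q\ee^V}^\infty|f(y)|\,y^{\kappa/2+\eta-1}\dd y\,.
\]

\noindent\textbf{Ad (a):} Take $c_0=\ee^{-u_0}$. Lemma~\ref{lem:decomp}\,(a) gives
$|f(x)|\ll Q^{\eta_0}T_h(-u_0)$. The claim follows since $\kappa/2+\eta-1\leq-1/4$.

\noindent\textbf{Ad (b):} Take $V=\frac92\log X$, and put
$T=\int_{X^{9/2}}^\infty|f(y)|y^{\kappa/2+\eta-1}\dd y$. As $Q\geq1$, we have
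$T_h(V)\leq Q^{-\eta}T$. The decomposition $h=h_1+h_2$ induces a decomposition
$f=f_1+f_2$, where $|f_2|\ll X^{\eta-\kappa/2}T$ on $[X,3X]$. The function $f_1$ is
holomorphic on the disc $|x-2X|\leq3X/2$. By Proposition~\ref{prop:unc}, it satisfies
there
\[
|f_1|\,\ll\,X^{-\kappa/2}(XQ)^\eta\exp\bigl(CX^{11/(2d)}\bigr)\|h\|_\eta
\,\ll\,X^{\eta-\kappa/2}\exp\bigl(CX^{99/(10d)}\bigr)\,T\,.
\]
On $[X,3X]$, the Taylor polynomial $P$ of degree $K$ at $2X$ differs from $f_1$ by
$O((2/3)^K)$ times this bound. Since $d\geq1000$, we have $99/(10d)<1/100$. For large
$X$, it follows that $|f-P|\ll X^{\eta-\kappa/2}T$ on $[X,3X]$, and so
$|\int f\dd\nu|\ll\|\nu\|X^{\eta-\kappa/2}T$. Finally, for $y\geq X$,
\[
X^{\eta-\kappa/2}y^{\kappa/2+\eta-1}\,=\,(Xy)^\eta(y/X)^{\kappa/2}y^{-1}
\,\leq\,(Xy)^{-1/4}\,.\qedhere
\]
\end{proof}

\section{Rounding and cancellation}\label{sec:tools}

\subsection{Vanishing moments from discrete choices}

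Proposition~\ref{prop:sweep}\,(b) requires moments to vanish exactly. We now achieve
this by switching some points on or off, at the price of a small density to their right.

\begin{proposition}[rounding]\label{prop:round}
Let $X$ be sufficiently large and $K=\lceil X^{1/100}\rceil$. Let $\cC\subset[X,2X)$ be
a finite set whose points $p$ carry labels $w_p\in\cW$. Assume that every subinterval of
$[X,2X)$ of length $X/(4K^4)$ contains at least $X^{0.949}$ points with each label. Let
$\nu$ be a finite $\cV$-valued measure on $[X,2X)$ with $|\nu(I)|\leq X^{0.938}$ for all
intervals $I$. Then there are a subset $\cC'\subset\cC$ and a function
$r\colon[2X,3X]\to\cV$ with $|r|\leq X^{-1/2}$ such that
\[
\nu+\sum_{p\in\cC'}w_p\delta_p+r
\]
annihilates all polynomials of degree at most $K$.
\end{proposition}

\begin{proof}
Cut $[X,2X)$ into $K^2$ consecutive intervals $J_i=[x_{i-1},x_i)$ of equal length. We
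successively construct sets $\cC_i\subset\cC\cap J_i$ and functions $r_i$ on
$[x_i,x_i+X]$ with $|r_i|\ll K^3/X$, such that
\begin{equation}\label{eq:local}
\nu_i+\sum_{p\in\cC_i}w_p\delta_p+r_i\,,\qquad\text{where}\quad
\nu_i=\Bigl(\nu-\sum_{j<i}r_j\Bigr)\Big|_{J_i}\,,
\end{equation}
annihilates the polynomials of degree at most $K$. Summation over $i$ then proves the
claim, with $r$ the restriction of $\sum_ir_i=O(K^5/X)$ to $[2X,3X]$.

At step $i$, we have $|\nu_i(I)|\leq2X^{0.938}$ for all intervals $I$. We first show
that there are $t_p\in[0,1]$, for $p\in\cC\cap J_i$, such that
$\nu_i+\sum_pt_pw_p\delta_p$ annihilates these polynomials. By the separation theorem
for compact convex sets, it suffices to verify
\begin{equation}\label{eq:sep}
\Bigl|\int\langle P,\mathrm{d}\nu_i\rangle\Bigr|\,\leq\,
\sum_{p\in\cC\cap J_i}\max\bigl\{\langle P(p),w_p\rangle,0\bigr\}
\end{equation}
for every $\cV$-valued polynomial $P$ of degree at most $K$.

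Let $S$ be the maximum of $\langle P(x),w\rangle$ over $x\in\overline{J_i}$ and
$w\in\cW$, attained at $x^*$ and $w^*$. By Lemma~\ref{lem:moves}, we have $|P|\ll S$ on
$J_i$. Each coordinate of $P$ has at most $K$ intervals of monotonicity, so its
variation on $J_i$ is $O(KS)$. By partial integration, the left side of \eqref{eq:sep}
is $O(X^{0.948}S)$. Next, $|\langle P,w^*\rangle|\leq S$ on $J_i$, because $\cW=-\cW$.
By Markov's inequality for polynomials, the derivative of $\langle P,w^*\rangle$ is at
most $2K^2S/|J_i|$ in modulus there. Thus $\langle P,w^*\rangle\geq S/2$ on a
subinterval of $J_i$ of length $X/(4K^4)$ next to $x^*$. The right side of
\eqref{eq:sep} is therefore at least $X^{0.949}S/2$, and \eqref{eq:sep} follows.

The solutions $(t_p)$ form a non-empty polytope, which is cut out of a cube by
$(K+1)\dim\cV$ linear equations. At a vertex, at most that many $t_p$ lie strictly
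between $0$ and $1$. Take a vertex, and put $\cC_i=\{p:t_p=1\}$. Every point of $J_i$
has distance at most $X/K^2$ from $[x_i,x_i+X]$. By Lemma~\ref{lem:legendre}, each of
the $O(K)$ fractional terms $t_pw_p\delta_p$ has the same moments up to order $K$ as a
function of size $O(K^2/X)$ on that interval. Let $r_i$ be the sum of these functions.
Then \eqref{eq:local} has the required property.
\end{proof}

\subsection{Cancellation under sparse changes}

To apply Proposition~\ref{prop:round} in a block, we need a power saving in the partial
sums of the coefficients. But the proposition itself alters so many primes that their
multiples could destroy this saving in later blocks. We will restore it by a further
alteration, which follows a density $M$. Here, we define $M$ and show that it is small.

\smallskip

We work with locally finite complex measures on $[0,\infty)$ under convolution. For a
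measure $N$ supported in $[1,\infty)$, the power series for $\ee^N$ and
$\log(\delta_0+N)$ are locally finite sums. To a Dirichlet series $F=\sum_na_nn^{-s}$,
we attach the measure
\[
[F]\,=\,\sum_n\frac{a_n}n\,\delta_{\lg n}\,,
\]
so that products become convolutions. Fix $\chi\in\cX$, and let
$\beta^{\pm1}=[L^0(\cdot,\chi)^{\pm1}]$. The bound $d_m(n)$ for the coefficients and
Lemma~\ref{lem:background}\,(ii) give
\begin{equation}\label{eq:beta}
|\beta^{\pm1}|\bigl([0,u]\bigr)\ll(1+u)^m\qquad\text{and}\qquad
|\beta^{\pm1}(I)|\ll2^{-u/3}
\end{equation}
for all bounded intervals $I\subset[u,\infty)$.

Put $A=4m+5$. We cut each block $[j,j+1)$ into $2^{\lfloor j/3\rfloor}$ equal half-open
\emph{short cells}, and also into $2^{\lfloor j/16\rfloor}$ equal half-open \emph{long
cells}. A prime $p$ \emph{belongs} to a cell if $\lg p$ lies in it.

Let $k\geq k_0\geq2$ be integers. Suppose that $\sigma^0$ has been altered to $\sigma$
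on a set $E\subset[2^{k_0},2^k)$ of non-exceptional primes. Then
$[L(\cdot,\chi)]=\beta*\ee^D$, where
\begin{equation}\label{eq:D}
D\,=\,\sum_{p\in E}\sum_{i\geq1}
\frac{\chi(\sigma_p^i)-\chi((\sigma^0_p)^i)}{i\,p^i}\,\delta_{i\lg p}\,.
\end{equation}
Given a function $M$ on $[k_0,k)$, we put $N=(D-M)|_{[0,k)}$ and
$H^{\pm1}=\beta^{\pm1}*\ee^{\pm N}$.

\begin{definition}[tameness]
The pair $(\sigma,M)$ is \emph{tame at level $k$} if the following hold for
$k_0\leq j<k$.
\begin{itemize}
\item[(T1)] At most $2^j|J|j^{-A}$ primes of $E$ belong to any short cell
$J\subset[j,j+1)$, and $|M(u)|\leq u^{-A}$ on $[j,j+1)$.
\item[(T2)] For every interval $I\subset[j,j+1)$, we have
$|N(I)|\leq2^{-j/300}|I|+2^{-j/3}$.
\end{itemize}
\end{definition}

The next lemma turns the exponent $A$ into almost $2A$. This gain will close our
induction.

\begin{lemma}[cancellation]\label{lem:cancel}
Let $(\sigma,M)$ be tame at level $k$. Then $|H^{\pm1}|([0,u])\ll(1+u)^m$ for $u\geq0$.
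For $u\geq1$ and every interval $I\subset[u,u+1]$, we have
\[
|H^{\pm1}(I)|\,\ll\,\bigl(|I|+2^{-u/16}\bigr)\,u^{3m+4-2A}\,.
\]
\end{lemma}

\begin{proof}
We treat $H$, as the proof for $H^{-1}$ is the same. By (T1), the reciprocals of the
primes of $E$ in $[2^j,2^{j+1})$ sum to at most $j^{-A}$. Hence $\|N\|\ll1$, and the
first claim follows from \eqref{eq:beta}. It implies the second claim for bounded $u$.
So let $u$ be large, and put $\lambda=|I|+2^{-u/16}$.

Write $N=N'+N''$ and $\beta=\beta'+\beta''$, where $N'$ and $\beta'$ are the
restrictions to $[0,u/5)$. Then
\begin{equation}\label{eq:three}
H\,=\,\beta'*\ee^{N'}+\beta''*\ee^{N'}+N''*\varTheta\,,\qquad
\varTheta\,=\,\beta*\ee^{N'}*\sum_{i\geq1}\frac{(N'')^{*(i-1)}}{i!}\,,
\end{equation}
where $|\varTheta|([0,u+1])\ll u^m$. For every translate $I'$ of $I$, \eqref{eq:beta}
and (T2) give
\[
|\beta''(I')|+|N''(I')|\,\ll\,2^{-u/1500}|I|+2^{-u/15}\,\ll\,2^{-u/1500}\lambda\,.
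\]
Thus the last two terms in \eqref{eq:three} contribute $O(\lambda u^m2^{-u/1500})$ to
$H(I)$. As $\|\beta'\|\ll u^m$, it remains to prove
\begin{equation}\label{eq:smooth}
\ee^{|N'|}(I')\,\ll\,\lambda\,u^{2m+4-2A}
\end{equation}
for all translates $I'\subset[4u/5,u+1]$ of $I$.

Let $M'$ be the restriction of $|M|$ to $[0,u/5)$, and let $E'=E\cap[1,2^{u/5})$. Put
\[
\varOmega\,=\,\Bigl[\,\prod_{p\in E'}(1-p^{-s})^{-2m}\Bigr]
\,=\,\sum_{n\in\langle E'\rangle}\frac{d_{2m}(n)}n\,\delta_{\lg n}\,,
\]
where $\langle E'\rangle$ is the set of positive integers with all prime factors in
$E'$. By \eqref{eq:D}, we have $\ee^{|N'|}\leq\varOmega*\ee^{M'}$. We use Rankin's
method, with $\theta\in(0,\frac12)$ defined by $2^{\theta u/5}=(u/5)^{A-2}$. The
function $2^{\theta v}v^{2-A}$ is logarithmically convex, so it is at most $2$ on
$[1,u/5]$. With (T1), this gives $2^{\theta v}M'(v)\leq2v^{-2}$ and
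$\sum_{p\in E'}p^{\theta-1}\ll1$. The latter bound implies
$\int2^{\theta v}\dd\varOmega(v)\ll1$.

Multiplication by $2^{\theta v}$ respects convolution. It follows that
$\varOmega*(\ee^{M'}-\delta_0)$ has a density of size $O(2^{-\theta v})$. Its mass on
$I'$ is thus $O(|I|u^{-4(A-2)})$, which is within the bound \eqref{eq:smooth}.

To estimate $\varOmega(I')$, take $n\in\langle E'\rangle$ with $\lg n\in I'$. Collecting
its prime factors one at a time, we find a factorisation $n=n_1n_2$ with
$u/5\leq\lg n_1<2u/5$. Then $\lg n_2>2u/5$ and $d_{2m}(n)\leq d_{2m}(n_1)d_{2m}(n_2)$.
For fixed $n_2$, the number $n_1$ lies in an interval $[x,2^\lambda x]$ with
$u/5\leq\lg x\leq2u/5$. Here $x^{-5/16}\leq\lambda\leq2$. By \eqref{eq:shiu}, the sum of
$d_{2m}(n_1)/n_1$ over this interval is $O(\lambda u^{2m})$. Therefore
\[
\varOmega(I')\,\ll\,\lambda u^{2m}\,\varOmega\bigl([2u/5,\infty)\bigr)
\,\ll\,\lambda u^{2m}\,2^{-2\theta u/5}\,\ll\,\lambda\,u^{2m+4-2A}\,.
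\]
This proves \eqref{eq:smooth}.
\end{proof}

We now define the density for the next block. For $k_0\leq j\leq k$, put
$H_j=\beta*\exp(N|_{[0,j)})$, so that $H_k=H$. Let $U$ be the function that equals
$U_I=H_j(I)/|I|$ on each long cell $I\subset[j,j+1)$, and that vanishes outside
$[k_0,k+1)$. On $[0,k+1)$, define
\begin{equation}\label{eq:M}
R\,=\,-U*H^{-1}\qquad\text{and}\qquad M^{[k]}\,=\,\log(\delta_0+R)\,.
\end{equation}
Both are functions that vanish on $[0,k_0)$. Their restrictions to $[0,k)$ depend only
on $N|_{[0,k-1)}$. Hence $M^{[k]}$ extends $M^{[k-1]}$ if $k>k_0$.

\begin{proposition}[the correcting density]\label{prop:correct}
Let $k_0$ be sufficiently large, and let $(\sigma,M)$ be tame at level $k$. Then the
following hold.
\begin{itemize}
\item[(a)] We have $|M^{[k]}(u)|\ll u^{-A-1}$ on $[k_0,k+1)$.
\item[(b)] We have $H*\exp M^{[k]}=H-U$ on $[0,k+1)$, and $|(H-U)(I)|\ll2^{-k/16}$ for
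every interval $I\subset[k,k+1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:cancel} applies to each $H_j$ and gives $|U(u)|\ll u^{3m+4-2A}$. In
particular, $\int|U|\ll1$.

\noindent\textbf{Ad (a):} We have $R(u)=-\sum_IU_I\,H^{-1}(u-I)$, where $I$ runs over
the long cells. The cells in blocks $[j,j+1)$ with $j+1>u/2$ contribute
\[
\ll\,u^{3m+4-2A}\,|H^{-1}|\bigl([0,u]\bigr)\,\ll\,u^{4m+4-2A}\,=\,u^{-A-1}\,.
\]
For any other cell, $u-I\subset[u',u'+1]$ with $u'=u-j-1\geq u/2>j$. Thus
$|I|\geq2^{-u'/16}$, and Lemma~\ref{lem:cancel} gives $|H^{-1}(u-I)|\ll|I|u^{-A-1}$.
Summing over these cells, we conclude that $|R|\leq Cw$, where $w(u)=u^{-A-1}$ for
$u\geq k_0$ and $w(u)=0$ otherwise. Now $w*w\leq2^{A+2}(\int w)\,w$, and $\int w\to0$ as
$k_0\to\infty$. For large $k_0$, the logarithmic series is therefore bounded by $2Cw$.

\noindent\textbf{Ad (b):} The identity is immediate from \eqref{eq:M}. The measure $H-U$
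has mass zero on each long cell of $[k,k+1)$. So at most two parts of long cells
contribute to $(H-U)(I)$. Each contributes $O(2^{-k/16})$, by Lemma~\ref{lem:cancel} and
the bound for $U$.
\end{proof}

\section{Counterexamples with integral Euler factors}\label{sec:main}

\subsection{The construction}

We can now prove our main result.

\begin{theorem}[Frobenius sequences with prescribed functional equations]\label{thm:main}
Let $G$ be a non-trivial finite group, and let $\kappa$, $\eta$ and $Z$ be as in
Section~\ref{sec:prelim}. For each $\chi\in\cX$, fix an admissible gamma factor
$\gamma_\chi=\gamma_{\overline\chi}$ and a sign $\omega_\chi=\omega_{\overline\chi}$.
Then there is a number $Q_0$ with the following property. For all numbers
$Q_\chi=Q_{\overline\chi}\geq Q_0$, and for any or no exceptional prime, there is a
Frobenius sequence $\sigma$ such that the following hold for all $\chi\in\cX$ and
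$g\in G$.
\begin{itemize}
\item[(a)] The functions $L(s,\chi)$ and
$\varLambda(s,\chi)=Q_\chi^s\gamma_\chi(s)L(s,\chi)$ are entire of finite order. The
latter is bounded in vertical strips and satisfies
$\varLambda(s,\chi)=\omega_\chi\varLambda(\kappa-s,\overline\chi)$.
\item[(b)] The function $L(s,\chi)$ vanishes on $Z$ and has no zero with $\Re s\geq1$.
\item[(c)] We have $\#\{p\leq x:\sigma_p=g\}=\pi(x)/|G|+O(x(\log x)^{-9})$.
\item[(d)] The sums $\sum_{n\leq x}a_\chi(n)$ are not $O(x^{2/3})$. In particular, the
Lindel\"of bound $L(\frac12+\ii t,\chi)=O((1+|t|)^\eps)$ fails for some $\eps>0$.
\end{itemize}
Moreover, there is a continuum of such sequences, no two of which give the same function
$L(s,\chi)$ for any $\chi\in\cX$.
\end{theorem}

\begin{proof}
We attach the data $(\gamma_\chi,Q_\chi,\omega_\chi)$ to the coordinate $z_\chi$ or
$\Re z_\chi$ of $\cV$, and the data $(\gamma_\chi,Q_\chi,-\omega_\chi)$ to the
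coordinate $\Im z_\chi$. A $\cV$-valued measure is called self-dual if each coordinate
is self-dual for its data.

We first fix a large integer $k_0$, with $\sum_{j\geq k_0}2^{-j/16}\leq\frac12$, and
choose $Q_0$ afterwards. For $k\geq k_0$, we construct the elements $\sigma_p$ with
$p<2^k$ by induction, subject to two conditions.
\begin{itemize}
\item[(I1)] For each $\chi$, the pair $(\sigma,M_\chi)$ is tame at level $k$. Here
$M_\chi=M_\chi^{[k-1]}$ is given by \eqref{eq:M} at the previous level, and $M_\chi=0$
if $k=k_0$.
\item[(I2)] There is a function $\psi_k\colon[2^k,\infty)\to\cV$ such that
$\sum_{n<2^k}a(n)\delta_n+\psi_k$ is self-dual and
\[
|\psi_k(y)|\,\leq\,\Bigl(\frac12+\sum_{k_0\leq j<k}2^{-j/16}\Bigr)y^{-1/16}
\,\leq\,y^{-1/16}\,.
\]
\end{itemize}
To start, put $\sigma_p=\sigma^0_p$ for $p<2^{k_0}$. Then (I1) is void. Apply
Proposition~\ref{prop:sweep}\,(a) in each coordinate to each $n<2^{k_0}$. Since
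$|a(n)|\ll d_m(n)$ and $\eta_0<\eta$, condition (I2) holds if $Q_0$ is large in terms of
$k_0$.

Now assume (I1) and (I2) for some $k$. Put $X=2^k$ and $K=\lceil X^{1/100}\rceil$, and
pick any sign $\eps_k=\pm1$.

\smallskip
\noindent\emph{Step 1: Restoring the power saving.}
Extend each $M_\chi$ to $M_\chi^{[k]}$. All definitions respect complex conjugation, so
we may regard $M$, $D$, $H$ and $U$ as $\cV$-valued, with convolution acting on each
component $\chi$ separately. Suppose that we alter some primes in $[X,2X)$ and include
them in $D$. Write $N_k=(D-M)|_{[k,k+1)}$, and keep $H$ and $U$ as defined at level $k$.
By Proposition~\ref{prop:correct}\,(b), we have on $[0,k+1)$
\begin{equation}\label{eq:block}
\sum_n\frac{a(n)}n\,\delta_{\lg n}\,=\,H*\ee^M*\ee^{N_k}
\,=\,(H-U)*(\delta_0+N_k)\,=\,H-U+N_k\,.
\end{equation}
The last step holds because each component of $H-U$ equals $\delta_0$ on $[0,1)$.

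Consider the $\cV$-valued function
\[
b_k(u)\,=\,\eps_k\,X^{-1/200}\cos(X^{1/4}u)\cdot(1,\ldots,1)\qquad(k\leq u<k+1)\,,
\]
which only serves to prove (d) and the final claim. Let $J\subset[k,k+1)$ be a short
cell, so that $X^{-1/3}\leq|J|\leq2X^{-1/3}$. By Lemma~\ref{lem:moves} and
Proposition~\ref{prop:correct}\,(a), we can write
\[
\int_J(M+b_k)\,=\,\sum_{g,g'\in G}c_{g,g'}\bigl(v(g')-v(g)\bigr)\,,\qquad
0\leq c_{g,g'}\ll|J|\,k^{-A-1}\,.
\]
For each pair $(g,g')$, select primes $p\neq q$ belonging to $J$ with $\sigma^0_p=g$,
whose reciprocals sum to $c_{g,g'}+O(1/X)$. Put $\sigma_p=g'$ for these primes. This
takes $O(X|J|k^{-A-1})$ primes. By \eqref{eq:ingham} and
Lemma~\ref{lem:background}\,(i), there are $\gg X|J|/k$ primes available for each $g$.
So the selections can be made disjoint, and they leave most primes of each type
untouched.

Let $a'(n)$ and $N'_k$ denote the values of $a(n)$ and $N_k$ after this alteration. The
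terms with $i\geq2$ in \eqref{eq:D} have variation $O(X^{-1/2})$ on $[k,k+1)$. Apart
from them, $N'_k-b_k$ has mass $O(1/X)$ and variation $O(|J|k^{-A-1})$ on each short
cell $J$. As there are at most $X^{1/3}$ short cells and $k_0$ is large, we get
\begin{equation}\label{eq:Nprov}
|(N'_k-b_k)(I)|\,\leq\,\tfrac12X^{-1/3}\qquad\text{for all intervals }I\subset[k,k+1)\,.
\end{equation}
Also, $\int_Ib_k=O(X^{-1/4})$. By \eqref{eq:block} and
Proposition~\ref{prop:correct}\,(b), the sum of $a'(n)/n$ over any subinterval of
$[X,2X)$ is $O(X^{-1/16})$. By partial summation and (I2), the measure
\[
\nu\,=\,\sum_{X\leq n<2X}a'(n)\delta_n-\psi_k|_{[X,2X)}
\]
satisfies $|\nu(I)|\leq CX^{15/16}\leq X^{0.938}$ for all intervals $I$.

\smallskip
\noindent\emph{Step 2: Rounding.}
In each short cell of $[k,k+1)$ and for each pair $(g,g')$, reserve
$\lceil X^{2/3-1/100}\rceil$ untouched primes $p\neq q$ with $\sigma^0_p=g$, and label
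them by $w_p=v(g')-v(g)$. Again, these sets can be taken disjoint. Let $\cC$ be their
union. A subinterval of $[X,2X)$ of length $X/(4K^4)$ covers $\gg X^{0.96-2/3}$ short
c7ells, so it contains $\gg X^{0.95}$ points with each label. Thus
Proposition~\ref{prop:round} applies and provides $\cC'$ and $r$.

For each $p\in\cC'$, we change $\sigma_p$ from $g$ to $g'$. The primes in $[X,2X)$ that
have not been altered keep $\sigma_p=\sigma^0_p$. The only multiple of a prime
$p\in\cC'$ below $2X$ is $p$ itself. Hence, for $n<2X$, we have $a(n)=a'(n)+w_n$ if
$n\in\cC'$, and $a(n)=a'(n)$ otherwise. Consequently,
\[
\nu^*\,=\,\sum_{X\leq n<2X}a(n)\delta_n-\psi_k|_{[X,2X)}+r
\]
annihilates all polynomials of degree at most $K$.

\smallskip
\noindent\emph{Step 3: Verification of \textup{(I2)}.}
The measure $\nu^*$ is supported in $[X,3X]$, and $\|\nu^*\|\ll Xk^m$.
Proposition~\ref{prop:sweep}\,(b) gives a function $\psi$ on $[X^{9/2},\infty)$ such
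that $\nu^*+\psi$ is self-dual and
\[
|\psi(y)|\,\ll\,k^mX^{3/4}y^{-1/4}\,\leq\,k^mX^{-3/32}y^{-1/16}\,.
\]
Add $\nu^*+\psi$ to the self-dual measure in (I2). The sum is
$\sum_{n<2X}a(n)\delta_n+\psi_{k+1}$, where
\[
\psi_{k+1}\,=\,\psi_k|_{[2X,\infty)}+r+\psi\,.
\]
As $|r(y)|+|\psi(y)|\leq X^{-1/16}y^{-1/16}$ for large $k_0$, condition (I2) holds for
$k+1$.

\smallskip
\noindent\emph{Step 4: Verification of \textup{(I1)}.}
In each short cell $J$, we have altered $O(X|J|k^{-A-1})$ primes in total, and
$|M(u)|\ll u^{-A-1}$. This gives (T1) for $j=k$, since $k_0$ is large. The measure
$N_k-N'_k$ has variation $O(X^{-1/100}|J|)$ on each short cell. With \eqref{eq:Nprov},
we obtain
\[
|N_k(I)|\,\leq\,CX^{-1/200}|I|+\tfrac12X^{-1/3}+CX^{-1/100}\bigl(|I|+X^{-1/3}\bigr)
\,\leq\,X^{-1/300}|I|+X^{-1/3}\,,
\]
which gives (T2). This completes the induction. Note that all conditions on $k_0$ were
independent of $k$, $q$, the numbers $Q_\chi$ and the signs $\eps_k$.

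\smallskip
\noindent\textbf{Ad (a):} The test functions decay rapidly. Letting $k\to\infty$ in
(I2), we see that $\sum_na(n)\delta_n$ is self-dual. We apply Lemma~\ref{lem:hecke} to
each coordinate. For real $\chi$, this gives the claims on $\varLambda(s,\chi)$. For
non-real $\chi$, the real and imaginary parts of the coefficients give functions
$\varLambda^+$ and $\varLambda^-$ with signs $\omega_\chi$ and $-\omega_\chi$. The
claims follow from $\varLambda(\cdot,\chi)=\varLambda^++\ii\varLambda^-$ and
$\varLambda(\cdot,\overline\chi)=\varLambda^+-\ii\varLambda^-$. As $1/\gamma_\chi$ is
entire of finite order, so is $L(s,\chi)$.

\noindent\textbf{Ad (b):} By Lemma~\ref{lem:hecke}, $\varLambda(s,\chi)$ vanishes on
$Z$, and hence so does $L(s,\chi)$. By Lemma~\ref{lem:background}\,(ii), $L^0(s,\chi)$
is holomorphic and non-zero for $\Re s>2/3$. By (T1), the reciprocals of the altered
primes have a finite sum. Thus $L/L^0$ is an absolutely and uniformly convergent product
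for $\Re s\geq1$, and it has no zero there.

\noindent\textbf{Ad (c):} This follows from Lemma~\ref{lem:background}\,(i) and (T1),
since $A\geq9$.

\noindent\textbf{Ad (d) and the final claim:} So far, the signs $\eps_k$ were arbitrary.
With $X=2^k$, consider
\[
S_k(\chi)\,=\,\sum_{X\leq n<2X}\frac{a_\chi(n)}n\cos(X^{1/4}\lg n)\,.
\]
We insert \eqref{eq:block} and write $N_k=b_k+(N'_k-b_k)+(N_k-N'_k)$. The second term
contributes $O(X^{1/4-1/3})$, by \eqref{eq:Nprov} and partial integration. The third
contributes $O(X^{-1/100})$. Hence
\[
S_k(\chi)\,=\,S_k^0(\chi)+\tfrac12\eps_kX^{-1/200}+O(X^{-1/100})\,,
\]
where the contribution $S^0_k(\chi)$ of $H-U$ is determined before $\eps_k$ is picked.
So the two signs lead to different values of $S_k(\chi)$, for every $\chi$. For a given
$\chi$, one of them leads to $|S_k(\chi)|\geq\frac13X^{-1/200}$.

We use the odd $k$ to enforce this inequality infinitely often for each $\chi$. The
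signs at even $k$ remain free, which gives the continuum. If the partial sums of
$a_\chi$ were $O(x^{2/3})$, partial summation would yield $S_k(\chi)=O(X^{-1/12})$, a
contradiction. Finally, the Lindel\"of bound for all $\eps>0$ would extend to
$\Re s\geq\frac12$ by the Phragm\'en--Lindel\"of principle. Perron's formula would then
give partial sums of size $O(x^{1/2+\eps})$, which we have just excluded.
\end{proof}

\subsection{Artin's functional equations without a number field}

Let $G$ be a finite non-abelian simple group whose non-trivial irreducible
representations all have dimension at least $1000$. Examples are the alternating groups
$A_n$ with $n>1000$, where the smallest dimension is $n-1$, and the Monster, where it is
$196883$. Fix an involution $\tau\in G$.

Consider a family $\iota$ of continuous homomorphisms
$\iota_p\colon\Gal(\overline{\QQ}_p/\QQ_p)\to G$, one for each prime, almost all of
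which are unramified. For a representation $\rho$ of $G$, let $L(s,\rho)$ be the product
of the local Artin $L$-factors of the representations $\rho\circ\iota_p$. Let
$\mathfrak f_\rho$ be the product of their Artin conductors, and put
\[
\varLambda(s,\rho)\,=\,\mathfrak f_\rho^{\,s/2}
\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^{\dim\rho}L(s,\rho)\,.
\]
If $\iota$ comes from a totally real Galois extension of $\QQ$ with group $G$, these are
its completed Artin $L$-functions.

\begin{theorem}[systems of Artin type]\label{thm:artin}
Let $G$ be as above, and let $Z\not\ni\frac12$ be any finite subset of the strip
$\frac14<\Re s<\frac34$. For every sufficiently large prime $q\equiv1\bmod4$, there is a
family $\iota$, ramified only at $q$, with the following properties.
\begin{itemize}
\item[(a)] For every representation $\rho$ of $G$, the function $\varLambda(s,\rho)$ is
meromorphic on $\CC$ and satisfies $\varLambda(s,\rho)=\varLambda(1-s,\overline\rho)$.
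Its only possible poles are at $0$ and $1$. Their order is the multiplicity of the
trivial representation in $\rho$.
\item[(b)] For each conjugacy class $C$ of $G$, the primes whose Frobenius element lies
in $C$ have natural density $|C|/|G|$.
\item[(c)] For every non-trivial $\rho$, the function $L(s,\rho)$ vanishes on $Z$. If
$\rho$ is also irreducible, $L(s,\rho)$ violates the Lindel\"of hypothesis.
\end{itemize}
There is a continuum of such families with pairwise different $L$-functions. In
particular, all but countably many of them do not come from a number field.
\end{theorem}

\begin{proof}
Take $\kappa=1$ and $\eta=\frac14$, and enlarge $Z$ so that it has the two required
symmetries. Let $\iota_q$ be the composition of the restriction to $\QQ_q(\sqrt q)$ with
the isomorphism $\Gal(\QQ_q(\sqrt q)/\QQ_q)\cong\langle\tau\rangle$. This extension is
totally and tamely ramified. So the Euler factor of $\rho$ at $q$ is
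$(1-q^{-s})^{-e_\rho}$ and the conductor is $q^{\dim\rho-e_\rho}$, where $e_\rho$ is the
dimension of the space fixed by $\rho(\tau)$.

Since $G$ is simple, every $\chi\in\cX$ is faithful, and thus $e_\chi<\chi(1)$. Hence
\[
Q_\chi\,=\,\bigl(q^{\chi(1)-e_\chi}\pi^{-\chi(1)}\bigr)^{1/2}
\]
tends to infinity with $q$. The factor $\gamma_\chi(s)=\Gamma(s/2)^{\chi(1)}$ has degree
$\chi(1)\geq1000$ and is admissible. As $Q_0$ does not depend on $q$, we can apply
Theorem~\ref{thm:main} for large $q$, with $\omega_\chi=1$ and exceptional prime $q$.
For $p\neq q$, let $\iota_p$ be the unramified homomorphism that sends the Frobenius
element to $\sigma_p$.

The claims for non-trivial irreducible $\rho$, as well as (b) and the continuum, now
follow from Theorem~\ref{thm:main}. For the trivial representation, $L(s,\rho)$ is the
Riemann zeta function. Finally, $\varLambda(s,\rho)$ is multiplicative in direct sums.
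The order of its poles is exact because $L(1,\chi)\neq0$ for $\chi\in\cX$.
\end{proof}

\begin{remark}[root numbers and tensor products]
The sign $+1$ in (a) is the one dictated by the local data. Indeed, $\det\rho$ is
trivial, so $\rho\circ\iota_q$ contains its ramified quadratic character an even number
of times. The root number of this character has square $1$, as $q\equiv1\bmod4$.

Since (a) covers all representations, it covers all Rankin--Selberg products and all
symmetric and exterior powers within the system. Theorem~\ref{thm:main}\,(c) also gives
Selberg's orthonormality relations
$\sum_{p\leq x}a_\chi(p)\overline{a_{\chi'}(p)}/p=\delta_{\chi,\chi'}\log\log x+O(1)$.
So none of this additional information implies the Riemann hypothesis. \exend
\end{remark}

\begin{cor}[zeta functions of Dedekind type]\label{cor:dedekind}
Let $n>1000$, and let $q\equiv1\bmod4$ be a sufficiently large prime. There are
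equidistributed permutations $\sigma_p\in A_n$ such that
\[
\zeta_\sigma(s)\,=\,(1-q^{-s})^{2-n}\prod_{p\neq q}\ \prod_{c\text{ cycle of }\sigma_p}
\bigl(1-p^{-|c|s}\bigr)^{-1}
\]
is holomorphic on $\CC$ apart from a simple pole at $s=1$, the function
$q^s(\pi^{-s/2}\Gamma(s/2))^n\zeta_\sigma(s)$ is invariant under $s\mapsto1-s$, and
$\zeta_\sigma(2/3)=0$. Here, $|c|$ is the length of $c$, and fixed points count as
cycles.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:artin} with $G=A_n$, $\tau=(12)(34)$ and $Z=\{2/3\}$ to the
permutation representation on $n$ letters.
\end{proof}

These are the Euler factors, the pole and the functional equation of a totally real
field of degree $n$ and discriminant $q^2$. The coefficients of $\zeta_\sigma$ are
non-negative integers, and $\zeta_\sigma/\zeta$ is entire.

\section{A crystalline eigenmeasure with masses $\pm1$}\label{sec:cryst}

We finally take $G=\{\pm1\}$, without an exceptional prime. A Frobenius sequence is then
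the same as a completely multiplicative function $a\colon\NN\to\{\pm1\}$. With
$\kappa=1$ and $\gamma(s)=\Gamma(ds/2)$, Theorem~\ref{thm:main} shows that the Selberg
class contains series with coefficients $\pm1$ of every real degree $d\geq1000$. Another
choice of $\kappa$ gives a summation formula of Guinand's shape. We use the convention
$\widehat\phi(\xi)=\int\phi(x)\ee^{-2\pi\ii x\xi}\dd x$.

\begin{theorem}[eigenmeasures with multiplicative signs]\label{thm:cryst}
Let $d\geq1000$ be real, and let $\omega=\pm1$. For every sufficiently small $c>0$,
there is a continuum of completely multiplicative functions $a\colon\NN\to\{\pm1\}$ such
that
\[
\mu\,=\,\sum_{n=1}^\infty a(n)\bigl(\delta_{cn^{1/d}}-\delta_{-cn^{1/d}}\bigr)
\]
satisfies $\widehat\mu=-\ii\omega\mu$. In particular, $\mu$ is a Fourier quasicrystal,
and all masses of $\mu$ and $\widehat\mu$ have modulus one.
\end{theorem}

\begin{proof}
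Take $\kappa=1/d$, $\eta=5/(4d)$, $Z=\varnothing$ and
$\gamma(s)=\Gamma(\frac{ds+1}2)$. This factor is admissible, since
$\frac d2(\frac\kappa2-\eta)+\frac12=\frac18$. Put $Q=(c\sqrt\pi)^{-d}$, which is large
for small $c$. The proof of Theorem~\ref{thm:main} provides a continuum of functions $a$
for which $\sum_na(n)\delta_n$ is self-dual.

Here, $\varphi(u)=\frac2d\ee^{3u/(2d)}\exp(-\ee^{2u/d})$. Let
$\phi_y(x)=x\ee^{-\pi y^2x^2}$. With $y=\ee^{t/d}$, the function $\vartheta(t)$ in
\eqref{eq:theta} is a non-zero constant multiple of $y^{3/2}\mu(\phi_y)$. Thus
\eqref{eq:theta} reads $y^{-3}\mu(\phi_{1/y})=\omega\mu(\phi_y)$. The measure $\mu$ is
tempered, as $|\mu|([-x,x])\leq2(x/c)^d$. Since
$\widehat{\phi_y}=-\ii y^{-3}\phi_{1/y}$, the odd tempered distribution
$\widehat\mu+\ii\omega\mu$ annihilates all $\phi_y$ with $y>0$. Differentiating with
respect to $y^2$ at $y=1$, we see that it annihilates all odd Hermite functions. These
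span a dense subspace of the odd Schwartz functions, so $\widehat\mu+\ii\omega\mu=0$.
\end{proof}

\begin{remark}[almost periodicity]
By a result of Favorov, every Fourier quasicrystal is strongly almost periodic as a
tempered distribution; see \cite[Sec.~2.3]{MRS26}. This applies to $\mu$, which is
clearly not translation bounded as a measure. In the hierarchy of \cite{MRS26}, our
examples therefore lie in the same class as Guinand's measure. They show that the
rigidity of unit masses in \cite{Co89,OU20} is lost once both signs and a support of
unbounded density are allowed, even for eigenmeasures. \exend
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK26} L.~Alon and M.~Kummer, A characterization of uniformly discrete
crystalline measures with unit weights, preprint (2026), arXiv:2611.24286.

\bibitem{BF81} J.~Beck and T.~Fiala, ``Integer-making'' theorems,
\emph{Discrete Appl. Math.} \textbf{3} (1981), 1--8.

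\bibitem{Bo23} I.~Bochkov, Helson zeta functions for characters with finitely many
values, \emph{Bull. London Math. Soc.} \textbf{55} (2023).

\bibitem{CG93} J.B.~Conrey and A.~Ghosh, On the Selberg class of Dirichlet series: small
degrees, \emph{Duke Math. J.} \textbf{72} (1993), 673--693.

\bibitem{Co89} A.~C\'ordoba, Dirac combs, \emph{Lett. Math. Phys.} \textbf{17} (1989),
191--196.

\bibitem{DH36} H.~Davenport and H.~Heilbronn, On the zeros of certain Dirichlet series,
\emph{J. London Math. Soc.} \textbf{11} (1936), 181--185.

\bibitem{DMV06} H.G.~Diamond, H.L.~Montgomery and U.M.A.~Vorhauer, Beurling primes with
large oscillation, \emph{Math. Ann.} \textbf{334} (2006), 1--36.

\bibitem{Dy09} F.~Dyson, Birds and frogs, \emph{Notices Amer. Math. Soc.} \textbf{56}
(2009), 212--223.

\bibitem{FPRS19} D.W.~Farmer, A.~Pitale, N.C.~Ryan and R.~Schmidt, Analytic
$L$-functions: definitions, theorems, and connections, \emph{Bull. Amer. Math. Soc.}
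\textbf{56} (2019), 261--280.

\bibitem{Fu15} R.~Furmaniak, \emph{On the structure and complex analysis of Dirichlet
series}, PhD thesis, Stanford University (2015).

\bibitem{Gu59} A.P.~Guinand, Concordance and the harmonic analysis of sequences,
\emph{Acta Math.} \textbf{101} (1959), 235--271.

\bibitem{Gu03} C.S.~G\"unt\"urk, One-bit sigma-delta quantization with exponential
accuracy, \emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 1608--1630.

\bibitem{In37} A.E.~Ingham, On the difference between consecutive primes,
\emph{Quart. J. Math. Oxford} \textbf{8} (1937), 255--266.

\bibitem{KP11} J.~Kaczorowski and A.~Perelli, On the structure of the Selberg class,
VII: $1<d<2$, \emph{Ann. of Math.} \textbf{173} (2011), 1397--1441.

\bibitem{KM58} J.-P.~Kahane and S.~Mandelbrojt, Sur l'\'equation fonctionnelle de
Riemann et la formule sommatoire de Poisson, \emph{Ann. Sci. \'Ecole Norm. Sup.}
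\textbf{75} (1958), 57--80.

\bibitem{Ko16} M.N.~Kolountzakis, Fourier pairs of discrete support with little
structure, \emph{J. Fourier Anal. Appl.} \textbf{22} (2016), 1--5.

\bibitem{KNS} A.~Kulikov, F.~Nazarov and M.~Sodin, Fourier uniqueness and non-uniqueness
pairs, arXiv:2306.14013.

\bibitem{KS20} P.~Kurasov and P.~Sarnak, Stable polynomials and crystalline measures,
\emph{J. Math. Phys.} \textbf{61} (2020), 083501.

\bibitem{MRS26} J.~Maz\'a\v{c}, C.~Richard and N.~Strungaru, On almost periodicity in
crystalline measures, preprint (2026), arXiv:2605.23884.

\bibitem{Mey16} Y.~Meyer, Measures with locally finite support and spectrum,
\emph{Proc. Natl. Acad. Sci. USA} \textbf{113} (2016), 3152--3158.

\bibitem{Na94} F.L.~Nazarov, Local estimates for exponential polynomials and their
applications to inequalities of the uncertainty principle type, \emph{St. Petersburg
Math. J.} \textbf{5} (1994), 663--717.

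\bibitem{OU20} A.~Olevskii and A.~Ulanovskii, Fourier quasicrystals with unit masses,
\emph{C. R. Math. Acad. Sci. Paris} \textbf{358} (2020), 1207--1211.

\bibitem{RV19} D.~Radchenko and M.~Viazovska, Fourier interpolation on the real line,
\emph{Publ. Math. IH\'ES} \textbf{129} (2019), 51--81.

\bibitem{Se20} K.~Seip, Universality and distribution of zeros and poles of some zeta
functions, \emph{J. Anal. Math.} \textbf{141} (2020), 331--381.

\bibitem{Se92} A.~Selberg, Old and new conjectures and results about a class of
Dirichlet series, in: \emph{Proceedings of the Amalfi Conference on Analytic Number
Theory (Maiori, 1989)}, Univ. Salerno (1992), 367--385.

\bibitem{Sh80} P.~Shiu, A Brun--Titchmarsh theorem for multiplicative functions,
\emph{J. Reine Angew. Math.} \textbf{313} (1980), 161--170.

\bibitem{Wei26} D.~Wei, Fourier quasicrystals with positive integer masses are sections
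of Lee--Yang cycles, preprint (2026), arXiv:2610.10652.

\bibitem{Wi44} A.~Wintner, Random factorizations and Riemann's hypothesis,
\emph{Duke Math. J.} \textbf{11} (1944), 267--275.

\end{thebibliography}

\end{document}
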